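\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{coredges}{Corollary \ref{edges}}
\newtheorem*{cormad}{Corollary \ref{mad}}
\newcommand{\size}[1]{\lVert#1\rVert}
\newcommand{\ind}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\operatorname{out}}
\newcommand{\AT}{\operatorname{AT}}
\title{The exact Kostochka--Yancey bound for Alon--Tarsi critical and online list critical graphs with many colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For all sufficiently large $k$, we prove that an $n$-vertex graph that is $k$-critical for the Alon--Tarsi number, for online list coloring or for list coloring has at least $\frac{(k+1)(k-2)n-k(k-3)}{2(k-1)}$ edges. This is the Kostochka--Yancey bound for ordinary critical graphs, and equality holds exactly for the $k$-Ore graphs. We derive it from a stronger fact: every $(k-1)$-colorable graph of maximum average degree at most $k-\frac2{k-1}$ has Alon--Tarsi number at most $k-1$.
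\end{abstract}

\section{Introduction}
A graph is \emph{$k$-critical} if it needs $k$ colors while its proper subgraphs need fewer. Dirac \cite{Dirac} and Gallai \cite{Gallai} gave the first nontrivial bounds on the number $\size G$ of edges of such a graph. Kostochka and Yancey \cite{KY} proved that, for $k\ge4$,
\begin{equation}\label{KYbound}
2\size G\ge C|G|-(C-2),\qquad\text{where } C=k-\frac2{k-1}.
\end{equation}
They also showed \cite{KYB} that equality holds precisely for the \emph{$k$-Ore graphs}, the graphs built from copies of $K_k$ by Ore compositions. Such graphs exist for every order $n\ge k$ with $n\equiv1\pmod{k-1}$.

The same question can be asked for list coloring, for online list coloring \cite{Schauz1,Zhu}, and for the Alon--Tarsi number $\AT(G)$. The latter is the least $q$ such that $\prod_{uv\in E(G)}(x_u-x_v)$ has a monomial with all exponents below $q$. It bounds the choice number \cite{AT} and the online choice number \cite{Schauz2} from above. We call $G$ \emph{$k$-list-critical}, \emph{online $k$-list-critical} or \emph{$k$-AT-critical} if the corresponding parameter is at least $k$ on $G$ and less than $k$ on every proper induced subgraph. (Some papers, including \cite{KR}, also treat graphs that are minimal for one fixed list assignment. Bound \eqref{KYbound} fails for those, as copies of $K_k$ joined in a row by single edges show.)

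Kostochka and Stiebitz \cite{KS} improved Gallai's bound for list coloring. Kierstead and Rabern \cite{KR} improved it further, for all three notions at once, by studying graphs with no induced subgraph that can be removed using an Alon--Tarsi orientation. Their bound and its refinements \cite{CR,Rabern,BCKX} give average degree $k-1+O(1/k)$. Recently Bradshaw \cite{Bradshaw} reached $k-1+\frac1{24}$ for list coloring with $k\ge352$, and suggested that the gain over $k-1$ should tend to $1$. We determine the gain exactly for large $k$; see Table \ref{tab}.

\begin{mainthm}
Let $k$ be sufficiently large. If a multigraph $G$ is $(k-1)$-colorable and $2\size{G[S]}<C|S|+2$ for every nonempty $S\subseteq V(G)$, then $\AT(G)\le k-1$.
\end{mainthm}

\begin{coredges}
Let $k$ be sufficiently large, and let $G$ be $k$-AT-critical, online $k$-list-critical or $k$-list-critical. Then $G$ satisfies \eqref{KYbound}, with equality if and only if $G$ is $k$-Ore. If $\chi(G)<k$, then $2\size G\ge C|G|+2$.
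\end{coredges}

\begin{cormad}
Let $k$ be sufficiently large. For graphs of maximum average degree at most $k-\frac2{k-1}$, being $(k-1)$-colorable, being $(k-1)$-choosable, being online $(k-1)$-choosable and having $\AT\le k-1$ are equivalent.
\end{cormad}

\begin{table}[ht]\centering
\begin{tabular}{|l|c|c|c|}\hline
& list & online list & Alon--Tarsi\\\hline
\cite{KR,CR,Rabern,BCKX} & $(2+o(1))/k$ & $(2+o(1))/k$ & $(2+o(1))/k$\\
Bradshaw \cite{Bradshaw} & $1/24$ & --- & ---\\
Here (sharp) & $1-\frac2{k-1}$ & $1-\frac2{k-1}$ & $1-\frac2{k-1}$\\\hline
\end{tabular}
\caption{Lower bounds, for large $k$, on the amount by which the average degree of a critical graph exceeds $k-1$ as its order tends to infinity.}\label{tab}
\end{table}

Our proof needs $k$ to be very large, and small $k$ remains open. It uses \eqref{KYbound}. The potential method, the cloning of low vertices and the contraction of color classes come from \cite{KY}. Potentials that depend on list sizes appear in \cite{BCKX,Bradshaw}. The random choice of nonadjacent pairs of neighbors is modeled on Reed's argument \cite{Reed}. The main new steps are Lemmas \ref{fold} and \ref{twins}, which allow identification and cloning in the graph polynomial, and Lemma \ref{oneclass}, which shows that almost all low vertices of a large clique are twins.

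\section{Critical graphs are irreducible}
Throughout, $q=k-1$ is large, and asymptotic notation refers to $q\to\infty$. Put
\[\eps=2/q,\qquad C=q+1-\eps,\qquad t=q^{1/1000},\qquad \theta=t^{-30},\qquad \rho=\lfloor 3/(2\theta)\rfloor .\]
From now on a \emph{graph} may have parallel edges and \emph{half-edges}, but no loops. A half-edge has just one end, and we think of it as an edge to $0$. Let $a(v)$ count the half-edges at $v$, and let $\mu(u,v)$ count the edges $uv$. We write $\size S$ for the number of edges inside $S$ and $e(A,B)$ for the number between $A$ and $B$; these ignore half-edges. The degree $d(v)$ includes half-edges. Put $h(v)=d(v)-q$, and call $v$ \emph{low} if $h(v)=0$. \emph{Colorable} means $q$-colorable, ignoring half-edges.

We use each vertex as a variable and put
\[P_G=\prod_{uv\in E(G)}(u-v)\prod_v v^{a(v)}\ \in\ \mathbb Q[V(G)]/(v^q:v\in V(G)).\]
Say that $G$ is \emph{AT} if $P_G\ne0$, and that a polynomial $Q$ \emph{kills} $G$ if $QP_G=0$. AT graphs are colorable \cite{AT}, and their subgraphs are AT. Form $G/W$ by deleting $W$ and turning each edge that leaves $W$ into a half-edge. Put $G\ind S=G/(V(G)-S)$. Call $G$ \emph{irreducible} if $G\ind S$ is not AT for any nonempty $S$. Call $G$ \emph{critical} if it is not AT but all its proper subgraphs are.

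\begin{lem}\label{basic}
(a) If $d(v)<q$ and $Q$ kills $G$ and does not involve $v$, then $Q$ kills $G-v$.

(b) Let $Q_1$ be homogeneous in the variables of $W$. If $Q_1$ does not kill $G[W]$, and $Q_2|_{W=0}$ does not kill $G/W$, then $Q_1Q_2$ does not kill $G$.
\end{lem}
\begin{proof}
For (a), take the coefficient of $v^{d(v)}$. For (b), some monomial multiple of $Q_1P_{G[W]}$ is a nonzero multiple of $\prod_{w\in W}w^{q-1}$. Multiplying by this product sets the variables of $W$ to zero in all other factors.
\end{proof}

So a critical graph is irreducible and has minimum degree at least $q$. To \emph{remove} a vertex always means to delete it when its degree is less than $q$. If the resulting graph is AT, so is the original one.

\begin{lem}\label{irr}
Every $k$-AT-critical, online $k$-list-critical or $k$-list-critical graph is irreducible.
\end{lem}
\begin{proof}
This is the argument of \cite[Section 2]{KR}. Suppose $G\ind S$ is AT. In the first case apply Lemma \ref{basic}(b). In the other cases $G[S]$ is online $f$-choosable, and so $f$-choosable, for $f(v)=q-e(v,V(G)-S)$ \cite{Schauz2}. Color $G-S$ first and then $S$. For the online game this is the cut lemma of \cite{Schauz1}.
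\end{proof}

\section{Reducing the graph polynomial}
Let $K$ be a clique, let $u\in K$, and let $z\notin K$ be nonadjacent to $u$. To \emph{fold} $z$ onto $u$, delete one edge $zv$ for each neighbor $v$ of $z$ in $K$, and identify $z$ with $u$.

\begin{lem}\label{fold}
If a folded graph is AT, so is the original graph.
\end{lem}
\begin{proof}
We may assume $|K|\le q$. Let $D$ be the Vandermonde product on $K$, and let $H_j$ be the complete symmetric polynomial of degree $j$. For $j>q-|K|$, the product $DH_j(K)$ is an alternant with an exponent at least $q$, so it is zero. Hence, in a new indeterminate $\tau$,
\[D\,H_{q-|K|}(\tau,K)\prod_{v\in K}(\tau-v)=D\tau^q=D\,(\tau-u)H_{q-1}(\tau,u).\]
Cancel the monic factor $\tau-u$ and put $\tau=z$. It follows that $P_G$ divides $H_{q-1}(z,u)F$, where $F$ is $P_G$ without the factors of the deleted edges. Now $z-u$ annihilates $H_{q-1}(z,u)$, and the elements $u^jH_{q-1}(z,u)$ with $j<q$ are linearly independent. So $H_{q-1}(z,u)F\neq0$ whenever $F|_{z=u}\ne0$.
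\end{proof}

Two vertices are \emph{twins} if they are joined by exactly one edge and otherwise have the same multiset of neighbors, counting $0$ once for each half-edge. This is an equivalence relation. A \emph{fan} from $z$ to a multiset $N$ consists of an edge $zw$ for each $w\in N$. Here $0$ is allowed as an end.

\begin{lem}\label{twins}
Suppose $G$ is not AT. Let $T$ be a set of $s\geq1$ low twins. Let $y$ be joined to each of them by exactly one edge, with $h(y)<s$. Let $U$ be the multiset of neighbors of a vertex of $T$ outside $T+y$, and $N$ that of $y$ outside $T$.
\begin{itemize}
\item[(a)] Replacing $y$ by a new twin of $T$ (\emph{cloning}) gives a graph that is not AT.
\item[(b)] If $z$ occurs more often in $U$ than in $N$, then $G-T-y$ together with the fan from $z$ to the multiset difference $N\setminus U$ is not AT.
\item[(c)] If $s=1$, each coefficient of $\prod_{u\in U}(\tau-u)-\prod_{w\in N}(\tau-w)$ kills $G-T-y$.
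\end{itemize}
\end{lem}
\begin{proof}
If $h(y)<0$, remove $y$ and $T$; then $G-T-y$ is not AT and everything is trivial. So let $h(y)\geq 0$, and work modulo the polynomials that kill $G-T-y$. Put $\delta(\tau)=\prod_{U}(\tau-u)$, $\nu(\tau)=\prod_N(\tau-w)$ and $\Delta(\tau)=(\tau-y)\delta(\tau)$. The degrees of $\delta$ and $\nu$ are $q-s$ and $q+h(y)-s<q$. Since $P_G=0$,
\[\nu(y)\det\bigl(x^j\Delta(x)\bigr)_{x\in T,\ 0\le j<s}=0 .\]
Let $\sigma$ be the remainder of $\tau^q$ on division by $\Delta$. Column operations turn the last column into $-\sigma(x)$. The other columns are monic, of the distinct degrees $\deg\Delta,\dots,q-1$. Comparing coefficients gives $\nu(y)\sigma(\tau)=0$.

Write $\tau^q=\pi\delta+\sigma'$ with $\deg\sigma'<\deg\delta$. Then $\sigma=\pi(y)\delta+\sigma'$, so $\nu(y)\pi(y)=0$ and $\nu(y)\sigma'=0$. As $\nu$ is monic of degree less than $q$, we get $\sigma'=0$. Thus $\tau^q=\pi\delta$. So the corresponding determinant for $s+1$ twins vanishes, which is (a).

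Also $\tau^q$ divides $\nu\pi$, and $\pi$ is monic, so $\delta$ divides $\nu$. This gives (c). For (b), cancel the common linear factors of $\delta$ and $\nu$ and put $\tau=z$.
\end{proof}

\begin{lem}\label{small}
(a) If $\sum_u\lfloor\mu(u,v)/2\rfloor>h(v)$ for every vertex $v$, then $G$ is AT.

(b) If $uv$ is an edge, $a(u)<a(v)$, and $(G-uv)/u$ is AT, then $G$ is AT.

(c) If the sum of a multiset $D$ of at most $q$ vertices kills $G$, then adding a vertex with neighbors $D$ and $q-|D|$ half-edges gives a graph that is not AT.
\end{lem}
\begin{proof}
(a) As a polynomial, $P_G=P_1P_2^2$, where $P_2$ has degree $j_v=\sum_u\lfloor\mu(u,v)/2\rfloor$ in $v$. On the unit torus, $P_G\overline{P_1}\prod v^{-j_v}=\pm|P_1P_2|^2$, which has nonzero integral. So $P_G$ has a monomial with exponents at most $d(v)-j_v<q$.

(b) This is the delete-and-save operation of \cite{BL,ZZZ}. With $f=q-a(v)$, we have $u^fv^{a(v)}=(u^f-v^f)v^{a(v)}$. Since $f\le q-1-a(u)$, the element $P_G$ divides $u^{q-1}P_{(G-uv)/u}$.

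(c) The derivation $\sum v^2\partial_v$ preserves the ideal $(v^q)$ and multiplies $P_G$ by a linear form. So it preserves the set of polynomials killing $G$. Hence all power sums of $D$ kill $G$, and so do its elementary symmetric polynomials.
\end{proof}

By (a), in an irreducible graph two low vertices are joined by at most one edge, and every set $Z$ satisfies
\begin{equation}\label{parallel}
\sum_{\{u,v\}\subseteq Z}\lfloor\mu(u,v)/2\rfloor\le\sum_{v\in Z}h(v).
\end{equation}

We also need a form of the Local Lemma. An \emph{option} is a possible value of a specified random variable.

\begin{lem}\label{sample}
Take finitely many independent finite random variables, and let some pairs of options of different variables \emph{conflict}. Suppose the expected number of conflicts at each variable is at most $1/100$. Suppose also that we are given sets of options, called \emph{tests}, with each variable involved in at most $q^{10}$ tests. Let each test have a bound that is at least $\sqrt t$ and at least $20$ times the expected number of its options chosen. Then some outcome has no conflict and exceeds no bound.
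\end{lem}
\begin{proof}
The bad events are the conflicts and the choices of $j$ given options from a test, where $j$ is its bound rounded up. Give an event $A$ involving $j$ options the weight $2^j\Pr(A)$. The weights belonging to one test sum to at most $(j/10)^j/j!\le2^{-j}$. So the weights of the events involving any one variable sum to less than $1/2$, and the general Local Lemma \cite{AS} applies.
\end{proof}

\section{Large cliques in a smallest counterexample}
We allow a graph to have one \emph{marked} vertex, which must have degree at most $q$ and at least $q-\rho$ half-edges. Put $g(0)=0$ and $g(a)=\max\{\theta a,\,1+\theta(a-1)/4\}$ for $a\ge1$. This function is increasing and subadditive, its increments are at most $1$, and $g(\rho)\le3/2$. Give an unmarked vertex the weight $w(v)=C-a(v)-g(a(v))$. Give the marked vertex the weight $\min\{f,2f-2\}$, where $f=q-a(v)$. The \emph{potential} of a vertex set is
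\[\varphi_G(S)=2+\sum_{v\in S}w(v)-2\size S .\]
This function is submodular.

\begin{thm}\label{tech}
If $G$ is colorable and not AT, then $\varphi_G(S)\le0$ for some nonempty $S$.
\end{thm}

A new half-edge lowers a weight by at most $2$. So, for $S$ disjoint from $W$,
\begin{equation}\label{glue}
\varphi_G(W\cup S)\le\varphi_G(W)-2+\varphi_{G/W}(S)-\sum_v\bigl(e(v,W)-g(e(v,W))\bigr).
\end{equation}
Here $v$ ranges over any unmarked vertices of $S$ without half-edges. Suppose Theorem \ref{tech} holds for a colorable irreducible graph $H$ and for all graphs with fewer vertices. Applying \eqref{glue} to a maximal set of nonpositive potential shows that
\begin{equation}\label{whole}
\varphi_H(V(H))\le0 .
\end{equation}

Until the end of Section \ref{mainsec}, let $G$ be a counterexample to Theorem \ref{tech}. Choose it with the fewest vertices, then the fewest edges and half-edges, and then the most pairs of twins. So $G$ is critical. Write $V=V(G)$ and $\varphi=\varphi_G$; all potentials are positive. By \eqref{glue} and \eqref{whole}, every nonempty $W\subsetneq V$ satisfies
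\begin{equation}\label{gap}
\varphi(V)\le\varphi(W)-2-\sum_v\bigl(e(v,W)-g(e(v,W))\bigr).
\end{equation}

We often enlarge a set as follows. Let $G_0$ be a proper induced subgraph of $G$, and let $W\subseteq V$. Let $F$ be a set of new edges and half-edges that keeps the marked vertex of degree at most $q$. Suppose $(G_0+F)/(W\cap V(G_0))$ is colorable and not AT. Let $S$ be the vertex set of a critical subgraph, and suppose this subgraph uses $j$ members of $F$. Then
\begin{equation}\label{absorb}
\varphi(W\cup S)\le\varphi(W)-2+2j .
\end{equation}
We call replacing $W$ by $W\cup S$ \emph{absorbing} $S$.

Given a clique $K$ and $v\in K$, fix one edge from $v$ to each other vertex of $K$. All other edges and half-edges at $v$ are \emph{extra}. There are $q+1-|K|+h(v)$ of them. Put $p_j=j(C+1-j)$. Then $p_1=C$, $p_q=2q-2$, and $p_j\ge2q-2$ for $2\le j\le q$.

\begin{lem}\label{Kq}
Let $K$ be a clique with $q$ vertices, and let $x\in K$ be low and not adjacent to the marked vertex. Let $z$ be the other end of the extra edge of $x$, possibly $0$. Start with $A=\{x\}$, and add vertices $u\in K-z$ with $h(u)<|A|$ for as long as possible. Then $|K-A-z|\ge2$.
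\end{lem}
\begin{proof}
Suppose not. If $K-A-z$ is nonempty, call its vertex $b$.

Consider $u\in A-x$ with no extra edge to $z$. Let $F_u$ be the fan from $z$ to the ends outside $A$ of the extra edges of $u$. Then $G-A+F_u$ is not AT. To see this, replace the vertices added before $u$ by twins of $x$, using Lemma \ref{twins}(a). Then apply Lemma \ref{twins}(b) to $u$, and remove the rest of $A$ in order.

Next we choose an initial set $W$. If $z=0$, take $W=\emptyset$, of potential $2$. Otherwise we find $y\in K$ and $W\ni y,z$ with $W\cap K\subseteq\{y,b\}$ and $\varphi(W)\le C$.

If $z\in K$, let $y=z$. Since $G$ is not AT, each coefficient of $\prod_{u\in N(x)}(\tau-u)-\tau^q$ kills $G-x$. The neighbor $z$ occurs twice, so differentiating at $z$ shows that $z^{q-1}$ kills $G-x$, and hence $G-A$. If $z$ has a half-edge, take $W=\{z\}$. If not, $(G-A)/z$ is not AT, and we absorb a set into $\{z\}$.

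If $z\notin K$, fix a coloring of $G$ and let $y\in K$ have the color of $z$. Identify $y$ and $z$ in $G-(A-y)$. The resulting graph is colorable. It is not AT: use $F_y$ if $y\in A$, and Lemma \ref{fold} if $y=b$. A critical subgraph must contain the identified vertex. By \eqref{whole} and subadditivity of $g$, it gives the required $W$.

Now suppose some $u\in A-W$ has no half-edge and no extra edge to $W$. Absorb a set using $G-A+F_u$, and repeat while such a vertex exists. At the end, let $e_u$ be the number of extra edges from $u$ to $W$, plus one if $u$ has a half-edge. Then $e_u\ge1$ for $u\in A-W$, and by \eqref{absorb} the potential has risen by at most $\sum_{u\in A-W}(2e_u-2)$. So, if $\varphi_0$ was the initial potential,
\[\varphi(W\cup K)\le\varphi_0+p_q-p_{|W\cap K|}-2|A-W| .\]
The right side is at most $0$ unless $b$ exists and $b\notin W$, in which case it is $2$. Then \eqref{gap} forces $W\cup K=V$. But now an extra edge or half-edge at $b$ has not been counted, so $\varphi(V)\le0$, a contradiction.
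\end{proof}

Call a vertex \emph{poor} if it is low, has no half-edge, and is not adjacent to the marked vertex.

\begin{lem}\label{oneclass}
In a clique with more than $q-\rho$ vertices, all but at most $\rho^5$ of the poor vertices lie in one twin class.
\end{lem}
\begin{proof}
Let $L$ be the set of poor vertices of the clique, and put $G_0=G-L$. Choose $x\in L$ whose twin class $T$ is largest. For $y\in L-T$, cancel common elements from the multisets $N(x)-y$ and $N(y)-x$, leaving $X$ and $Y$ respectively. These have equal size, at most $\rho$, and lie in $G_0$. Call their elements \emph{ports}. By Lemmas \ref{twins}(c) and \ref{basic}(a),
\begin{equation}\label{rel}
\text{each coefficient of }\prod_{u\in X}(\tau-u)-\prod_{u\in Y}(\tau-u)\text{ kills }G_0.
\end{equation}

\smallskip\noindent\textbf{Claim 1.} \emph{There is $W_y\subseteq V(G_0)$ with $\varphi(W_y)\le9\rho^3$ such that}
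\begin{itemize}
\item[(i)] \emph{every coloring of $G_0$ puts the same multiset of colors on $X-W_y$ and $Y-W_y$;}
\item[(ii)] \emph{the form $\ell_y=\sum_{u\in Y\cap W_y}u-\sum_{u\in X\cap W_y}u$ kills $G_0$.}
\end{itemize}
Choose $W=W_y$ maximal such that $\varphi(W)\le2+4\rho^2j$, where $j$ is the number of ports in $W$. Let $F$ consist of at most $2\rho^2$ edges and half-edges on the ports outside $W$. By \eqref{absorb} and maximality,
\[\text{if $G_0+F$ is colorable, then $(G_0+F)/W$ is AT.}\tag{$*$}\]
A coloring of $G_0$ partitions the ports outside $W$. It suffices to prove (i) for a coloring whose partition is not properly refined by that of another coloring. Let $F$ join all pairs of these ports that have different colors. If two of them, $u$ and $v$, have the same color, then $G_0+F+uv$ is not colorable. So $u-v$ kills $G_0+F$.

Work modulo the polynomials killing $(G_0+F)/W$. By Lemma \ref{basic}(b), the two products in \eqref{rel} are equal after setting the ports in $W$ to $0$ and identifying ports of equal color. If (i) fails, cancel common factors and substitute a remaining port for $\tau$. This gives a fan, proper for the coloring, whose addition contradicts $(*)$. So (i) holds.

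By (i) and \eqref{rel}, the form $\ell_y$ kills $G_0+F$. By $(*)$ and Lemma \ref{basic}(b), it kills $G[W]$, and hence $G_0$. This proves the claim. Put $d_y=|Y\cap W_y|$, counted with multiplicity.

\smallskip\noindent\textbf{Claim 2.} \emph{At most two vertices $y\in L-T$ have $d_y\le1$.}

Fix a coloring of $G$. The $q-|T|+1$ neighbors of $x$ outside $T$, counted with multiplicity, use at most $q-|T|$ colors. So two of them have the same color. Suppose $y$ is not one of these two, and $d_y\le1$. Replacing $y$ by a twin $x^*$ of $T$ gives a colorable graph that is not AT and has more pairs of twins than $G$. A critical subgraph of it contains $x^*$ and all $q$ neighbors of $x^*$. By \eqref{whole}, its other vertices form a set $R\supseteq N[x]-y$ with $y\notin R$ and $\varphi(R)\le2q-C$. We enlarge $R$ inside $V-y$ until it contains $Y$, without raising its potential.

Suppose $u\in Y-W_y$ is not in $R$. In $G-y$, discard the half-edges and contract the color classes of a coloring of $R$ to vertices of a $K_q$. Join $u$ to the classes meeting $X$. By (i), this graph is not colorable. Take a $k$-critical subgraph. Let it have $j$ vertices in the $K_q$ and the set $S$ of other vertices. Then $S\ne\emptyset$, and $j\ge1$ since $G$ is colorable. By \eqref{KYbound},
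\[\varphi(R\cup S)-\varphi(R)\le C-2-p_j+2\min\{j,\rho\}\le0 .\]
Repeating this, we may assume $Y-W_y\subseteq R$.

At most one element $u$ of $Y$ is now missing. By \eqref{rel}, $u$ kills $G_0/(R-L)$. So we can absorb sets using one new half-edge at $u$, until $u\in R$. Now $\varphi(R+y)\le(2q-C)+C-2q=0$, a contradiction. This proves Claim 2.

\smallskip
Every multiset $X$ consists of ends of the at most $\rho$ extra edges of $x$. So a union of at most $\rho$ sets $W_y$ contains all the sets $X\cap W_y$. Add the marked vertex, if there is one. We get $W\subseteq V(G_0)$ with $\varphi(W)\le10\rho^4$.

Process each $y$ with $d_y\ge2$ as follows. While $D=(Y\cap W_y)-W$ is nonempty, its sum kills $G_0/W$, by (ii). Add to $G_0/W$ the vertex from Lemma \ref{small}(c), and mark it. This graph is colorable and not AT. Add to $W$ the old vertices of a critical subgraph. If that subgraph avoids the new vertex, $\varphi(W)$ drops. Otherwise all of $D$ is added, and by \eqref{glue} and \eqref{whole} the potential rises by at most $\max\{|D|-2,0\}\le d_y-2$.

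At the end, $W$ avoids $L$ and each processed $y$ has at least $d_y$ edges to $W$. By \eqref{gap},
\[0<\varphi(V)\le10\rho^4+\sum_y\bigl(d_y-2-d_y+g(d_y)\bigr)\le10\rho^4-\tfrac12|\{y:d_y\ge2\}| .\]
The lemma follows.
\end{proof}

\section{Paying for clusters}
Let $V^*$ be the set of unmarked vertices. It is nonempty, since a marked vertex with $q$ half-edges has potential $0$. Give $v\in V^*$ the \emph{charge}
\[h(v)-1+\eps+g(a(v)),\]
plus $2$ for each edge to the marked vertex. Since $\varphi(V)>0$, the total charge is less than $2+2\rho$. We will show that it is at least $\Theta=3\rho$.

Only poor vertices have negative charge. A \emph{cluster} is a twin class $T$ of at least $\theta q/100$ poor vertices that lies in a clique with more than $q-\rho$ vertices. Put $\Lambda=q^{0.2}$, $\gamma=10^{-3}$ and $\kappa=10^{-6}$.

\begin{lem}\label{pay}
There are a set $Y\subseteq V^*$ and a transfer of charge with these properties.
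\begin{itemize}
\item[(a)] Each vertex of $V^*-Y$ receives $\theta$ for every edge to $Y$. The charge left for $Y$ is nonnegative, and is at least $\Theta$ if $Y\neq\emptyset$.
\item[(b)] Each vertex of a cluster outside $Y$ receives a further $1$.
\item[(c)] A vertex $v\notin Y$ gives nothing if $h(v)\le\Lambda$, and at most $(1-\kappa+o(1))h(v)$ otherwise.
\end{itemize}
\end{lem}
\begin{proof}
For each cluster $T$, write $s=|T|$, fix $x=x_T\in T$, and fix a maximal clique $K_T\supseteq T$ with more than $q-\rho$ vertices. Maximal cliques are unions of twin classes, and by Lemma \ref{oneclass} $K_T$ contains no other cluster. A vertex of $K_T$ with $h\le\Lambda$ has at most $2\Lambda$ extra edges, so it has no neighbor in another cluster.

If at least $q^{0.9}$ vertices of $K_T$ have $h>\Lambda$, each of them gives $q^{0.1}$ to $T$. This pays for $T$, at a cost of $O(q^{-0.87})$ per edge. From now on we consider only the other clusters.

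The \emph{core} $Q_T$ consists of $T$ and the vertices $u\in K_T$ with $h(u)\le\Lambda$ and $\mu(u,x)=1$. So $|Q_T|\ge q-2q^{0.9}$. Cores are disjoint, and a core vertex has at most $2\Lambda$ neighbors in other cores.

A neighbor $z$ of $x$ \emph{misses} $u\in Q_T-z$ if $\mu(z,u)<\mu(z,x)$. It is \emph{loose} for $T$ if it misses at least $\sqrt q$ vertices, and \emph{tight} otherwise. Define:
\begin{itemize}
\item $F(z)$, the number of edges from $z$ to clusters for which it is loose;
\item $n(z)=\sum\mu(z,x_T)$, summed over the clusters for which it is tight;
\item $M(z)=\sum e(z,Q_T-T)$, summed over the clusters for which it is not tight.
\end{itemize}
Counting edges gives
\begin{equation}\label{deg}
h(z)\ge(n(z)-1)q+F(z)+M(z)-3n(z)q^{0.9}.
\end{equation}

\smallskip\noindent\textbf{Two consequences of irreducibility.} For each cluster $T$ for which $z$ is loose, choose a missed vertex $u_T$. By Lemma \ref{sample}, these can be chosen pairwise nonadjacent. Consider $G\ind S$, where $S$ consists of $z$ and the sets $T+u_T$. Lemma \ref{twins}(b) replaces each $T+u_T$ by at most $2\Lambda$ half-edges at $z$. Afterwards $z$ cannot be removable, so
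\begin{equation}\label{add1}
h(z)\ge(1-o(1))F(z).
\end{equation}

Now let $z,z'$ be nonadjacent and both tight for $T$. A cluster for which $z$ is loose is \emph{blocked} by $z'$ if all but $\sqrt q/2$ of the vertices missed by $z$ are adjacent to $z'$. Let $\mathcal F$ be a family of clusters, each loose for one of $z,z'$ and not blocked by the other. Then
\begin{equation}\label{add2}
h(z)+h(z')\ge q-o(q)+(1-o(1))\,e\bigl(\{z,z'\},\textstyle\bigcup\mathcal F\bigr).
\end{equation}
To see this, let $S$ also contain $z'$ and the common neighbors of $z,z'$ in $Q_T$. Replace the members of $\mathcal F$ by fans as above, choosing the missed vertices so that no edge $zz'$ appears. Fold $z'$ onto $z$. Now $T$, and then all these common neighbors, can be removed. The remaining vertex must have degree at least $q$, which is \eqref{add2}.

\smallskip\noindent\textbf{The rules.} A cluster is \emph{huge} if $s>0.9q$. A \emph{link} is a vertex with $h\le1.2q$ that has exactly two edges to $\{x_T:T\text{ huge}\}$. By \eqref{deg} and \eqref{add1}, a link is tight for no further cluster.

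Each $z$ with $h(z)>\Lambda$ gives $1/2$ along every edge counted by $F(z)$. It gives $0.52$ instead if the cluster is huge and $z$ is not a link. Let $B(z)$ be what then remains of $(1-\kappa)h(z)$; by \eqref{add1}, $B(z)\ge0.47h(z)$. Divide $B(z)$ into $n(z)$ equal shares among the clusters for which $z$ is tight. If one of those is huge, cap the shares of the non-huge ones at $0.47q$ and divide the excess among the huge ones.

Fix $T$. Put $\lambda=\frac12-\kappa$ if $T$ is huge, and $\lambda=0.47$ otherwise. From \eqref{deg} we obtain the following.
\begin{itemize}
\item If $z$ is tight for $T$ and $n(z)\ge2$, each share is at least $\lambda q-o(q)$.
\item If $z$ is tight for $T$, $n(z)=1$ and $h(z)\le1.2q$, then $z$ gives $T$ at least $\lambda(h(z)+M(z))-o(q)$.
\item If $T$ is huge and $h(z)>1.2q$, then $z$ gives $T$ at least $0.52s$ for each edge $zx$.
\end{itemize}
Call a tight neighbor \emph{light} if $h<q-q^{0.95}$. Light vertices have $n=1$, and they include $Q_T-x$. An edge from $x$ to a vertex that is not light brings $T$ at least $s/2$ if that vertex is loose, and at least $\lambda q-o(q)$ if it is tight.

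Two nonadjacent light vertices $z,z'$ together bring at least
\begin{equation}\label{pair}
\lambda\bigl(q+\min\{h(z),h(z')\}\bigr)-o(q).
\end{equation}
If neither blocks a cluster of the other, then \eqref{add2} gives $F(z)+F(z')\le h(z)+h(z')-q+o(q)$, and \eqref{pair} follows. If $z'$ blocks a cluster of $z$, then $M(z')\ge q-h(z)-o(q)$, and again \eqref{pair} follows. Now take three pairwise nonadjacent light vertices, the least value of $h$ among them being $h_1$. Summing \eqref{pair} over their pairs and using \eqref{add2}, we see that they bring at least $\lambda(2q+h_1/2)-o(q)$.

A \emph{resource} is an edge from $x$ to a non-light vertex, or a nonadjacent pair of light vertices. There are two disjoint resources, or three pairwise nonadjacent light vertices. Otherwise $x$ and $q-1$ light vertices form a clique containing all but at most one vertex of $Q_T$. The set $A$ in Lemma \ref{Kq} would then be this whole clique, a contradiction.

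So a cluster that is not huge receives at least $s$, and a huge one receives at least $s-3\kappa q$. Moreover, a huge cluster receives at least $s+\gamma q/5$ unless $x$ has two edges, whose ends we call \emph{ports}, such that the other $q-1$ vertices of $N[x]$ have $h<\gamma q$. By \eqref{add2}, these vertices then form a clique $A_T$.

\smallskip\noindent\textbf{Huge clusters with two ports.} Suppose both edges end at the same vertex $b$. By Lemma \ref{Kq}, some $u\in A_T$ has $\mu(u,b)<2$. Applying Lemma \ref{twins}(b) in $G\ind{T+u+b}$ gives $h(b)\ge2s-\gamma q-3>1.2q$. So $T$ receives at least $1.04s$.

Now let the ports be distinct. By Lemma \ref{Kq}, each port $b$ has a non-neighbor $u\in A_T$. If $b$ is tight, then $h(b)\ge(1-\gamma)q-o(q)$ by \eqref{add2}. Hence every port gives at least $0.49s$.

We claim that a port $b$ that is not a link gives at least $0.52s$. This is immediate from the rules unless $b$ is tight, $n(b)=1$ and $h(b)\le1.2q$. In that case no cluster for which $b$ is loose is huge. If $u$ blocks none of them, \eqref{add2} gives $B(b)\ge0.9q$. If $u$ blocks one, then $b$ is adjacent to all but $\gamma q+o(q)$ vertices of its core. So $M(b)\ge0.09q$ and $B(b)\ge0.53q$.

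Thus every huge cluster receives at least $s+\gamma q/5$, except for the \emph{chain clusters}, which have two distinct links as ports. A link gives at least $0.44q$ for each of its two edges. So every other huge cluster can spare $\gamma q/10$ for each edge from its vertex $x$ to a link.

\smallskip\noindent\textbf{Chains.} View the chain clusters as the edges of a graph on the links. Its maximum degree is at most $2$. A link has at most $0.4q$ edges outside its two huge clusters.

Suppose this graph has a cycle. Consider $G\ind S$, where $S$ consists of the links and cliques $A_T$ of the cycle. Going around the cycle, fold each link onto a non-neighbor in the next clique. The rest of each clique can then be removed, and so can the folded vertices. This contradicts irreducibility.

So the components are paths. Each path receives $\gamma q/10$ from the huge cluster beyond each of its ends. This pays for a path with only one cluster. Consider a path $b_0,T_1,b_1,\dots,T_\ell,b_\ell$ with $\ell\ge2$. Write $A_i=A_{T_i}$ and $s_i=|T_i|$, and put
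\[P=A_1\cup\dots\cup A_\ell\cup\{b_1,\dots,b_{\ell-1}\}.\]
We select a set $E_0$ of edges of $G[P]$. First take one edge for each pair inside each $A_i$.

For $0<i<\ell$, every non-neighbor of $b_i$ in $A_i$ is adjacent to every non-neighbor of $b_i$ in $A_{i+1}$. Otherwise we could fold two of them onto $b_i$ and remove all of $G\ind{A_i\cup A_{i+1}+b_i}$. Select a spanning double star of this complete bipartite graph, and one edge from $b_i$ to each of its neighbors in $A_i\cup A_{i+1}$. This makes $2q-3$ edges.

For $1<i<\ell$, take $u\in A_{i-1}$ not adjacent to $b_{i-1}$, and $u'\in A_{i+1}$ not adjacent to $b_i$. There is an edge between $\{u,b_{i-1}\}$ and $\{u',b_i\}$. Otherwise three folds would identify these four vertices and allow the three cliques, and then the folded vertex, to be removed. Select one such edge.

All selected edges are distinct, and
\[C|P|-2|E_0|=C(\ell q-1)-\ell(q-1)(q-2)-(\ell-1)(4q-6)-2(\ell-2)<3q .\]
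Call an end in $P$ of an unselected edge or half-edge \emph{free}. The charge of $P$ is at least the number of free ends minus $3q$, plus $1$ for each vertex with a half-edge or an edge to the marked vertex. A free end pays for the gift, if any, along its edge to a cluster outside $P$, and also for the amount $\theta$ in (a).

All but two vertices $v\in Q_{T_1}$ have at least $1+h(v)$ free ends, and none of them makes a gift. At most $s_1+\rho^5$ of them are poor. So $Q_{T_1}$ contributes at least $2q-s_1-o(q)$.

The link $b_0$ gives at least $s_1/2-\kappa q-o(q)$, except possibly when it is tight for $T_1$ and $n(b_0)=1$. In that case it gives at least $\lambda h(b_0)-o(q)$. By \eqref{add2}, its other huge cluster is then blocked by a non-neighbor $u\in A_1$. This supplies $q-h(b_0)-o(q)$ further free ends at $u$ that carry no gift, which makes up the difference.

The same holds at the other end. So the net charge of $P$ is at least
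\[(2q-s_1)+(2q-s_\ell)-3q+\tfrac12(s_1+s_\ell)-3\kappa q\ge-3\kappa q .\]
With the $\gamma q/5$ it has received, $P$ has more than $\Theta$. Let $Y$ be the union of these sets $P$.
\end{proof}

We make one more transfer. For $v\in V^*-Y$, let $m(v)$ be the maximum of $h(v)$ and the multiplicities $\mu(u,v)$ with $u\in V^*-Y$. Call $v$ \emph{large} if $m(v)>t$, and \emph{small} otherwise. A large $v$ with $h(v)<m(v)/4$ takes $\kappa m(v)/12$ from a neighbor $u$ with $\mu(u,v)=m(v)$. Apply Lemma \ref{small}(a) to $u$ and the vertices that take from it. This shows that their values $m(v)$ sum to at most $3h(u)$, so $u$ loses at most $\kappa h(u)/4$.

Call a poor vertex \emph{unpaid} if it lies in no cluster. By Lemma \ref{oneclass}, a clique with more than $q-\rho$ vertices has at most $\theta q/50$ unpaid vertices.

\section{Main theorem: sparse colorable graphs are Alon--Tarsi}\label{mainsec}
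Let $S\subseteq V^*-Y$. For $v\in S$, put $\out(v)=d(v)-e(v,S)$. Let $\beta(v)$ be the present charge of $v$ plus $\theta\,e(v,V^*-Y-S)$. Then
\[
\beta(v)\ge\begin{cases}
\theta\out(v)+\kappa h(v)/4&\text{if }h(v)\ge2,\\
\theta\out(v)+\eps&\text{if }h(v)=1,\\
\theta\max\{\out(v)-1,0\}/4+\eps&\text{if $h(v)=0$ and $v$ is not unpaid.}
\end{cases}
\]
For unpaid $v$ the last bound holds with $1$ subtracted. In every case $\beta(v)\ge\theta\out(v)-1$, and a large vertex has $\kappa m(v)/16$ more than this. For $Z\subseteq S$, define the \emph{balance}
\[\beta(Z)=\sum_{v\in Z}\beta(v)-\theta\,e(Z,S-Z).\]
Call a nonempty $S$ \emph{stable} if one of the following holds:
\begin{itemize}
\item[(S1)] every nonempty $Z\subseteq S$ has $\beta(Z)<0$;
\item[(S2)] $S=V^*$, and every nonempty $Z\subseteq S$ has $\beta(Z)<\Theta$.
\end{itemize}

\begin{lem}\label{stable}
No set is stable.
\end{lem}
\begin{proof}
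Suppose $S$ is stable. We show that $G\ind S$ is AT, contrary to irreducibility. The balances of single vertices give $m(v)=O(\theta q)$ and $\out(v)\le0.51q$ for all $v\in S$.

\smallskip\noindent\textbf{Step 1. Large cliques.} Choose disjoint cliques in $S$ with at least $q-t^{20}$ vertices greedily, always taking a largest one available. Let $Q$ be one of them, and put $r=q-|Q|$. An extra edge is \emph{inside} if it ends in $Q$, and \emph{leaving} if it ends in $S-Q$.

A vertex with $h\ge2$ contributes at least $\kappa h/5$ to $\beta(Q)$. The other vertices together contribute at least $-2\theta t^{20}q$. Hence the values $h\ge2$ in $Q$ have sum $O(q/t^{10})$. So all but $q/t^9$ vertices of $Q$ have $h\le1$, and no vertex has more than $q/t^9$ extra edges. In particular, once two vertices of $Q$ have been deleted, the others can be removed, starting with those that have $h\le1$.

(Q1) \emph{At most $q/10$ vertices of $Q$ have $h\le1$ and at least $h+1$ inside extra edges.}

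Otherwise order them by their number of half-edges in $G\ind Q$. Choose $x,y$ in the upper half with $\mu(x,y)=1$. Let $Z$ consist of the ends of $h(x)+1$ inside extra edges of $x$ and $h(y)+1$ of $y$. Choose three vertices in the lower half, outside $Z$, having only single edges to $Z+x+y$ and to each other. In $G\ind{Q-Z}$, each of the three has at least $h(x)+1$ fewer half-edges than $x$, and fewer than $y$. Apply Lemma \ref{small}(b) $h(x)+1$ times to $x$ and once to $y$. Then $x$, $y$ and all the rest can be removed, a contradiction.

(Q2) \emph{Each $z\in S-Q$ has multiple edges to at most $q/1000$ vertices of $Q$.}

Otherwise fold $z$ onto a non-neighbor $u\in Q$ in $G\ind{Q+z}$. Take two such vertices $y_1,y_2$ with $h\le1$ and $\mu(y_1,y_2)=1$. They now have degree at most $q$. If one has smaller degree, remove both. If they are low but not twins, apply Lemma \ref{twins}(b) to them. If they are low twins, apply it to them and a third vertex with $h\le1$ that has single edges to $y_1,y_2,u$ and at most one edge to $z$. In each case $y_1,y_2$ disappear and $O(t^{20})$ edges are added. Then everything can be removed, the folded vertex last.

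(Q3) \emph{At most one $z\in S-Q$ has $0.9q$ or more neighbors in $Q$.}

Suppose there are two. If possible, fold them onto distinct non-neighbors in $Q$. Otherwise they have the same unique non-neighbor, and they are nonadjacent by the choice of $Q$; fold both onto it. Their common neighbors with $h\le1$ can now be removed, and then everything else.

Let $V_Q$ be the set of vertices of $Q$ with $h\le1$ that have at least $h+1$ extra edges in $S$, at least one of them leaving. Let $V'_Q$ consist of the low vertices of $Q$ and those with $h=1$ that have a leaving edge.

(Q4) \emph{We have $|V_Q|\ge1/(2\theta)$ and $|V_Q'|\ge q/100$.}

Suppose $|V'_Q|<q/100$. By (Q1), at least $0.8q$ vertices have $h=1$, no leaving edge, and $\out\ge r+1$. So
\[\beta(Q)\ge\theta q\bigl(0.8(r+1)-0.01(r+2)-0.02\bigr)>\Theta,\]
a contradiction.

Next, a vertex outside $V_Q$ with $h\le1$ contributes at least $\eps$ to $\beta(Q)$. If it is not counted in (Q1), it contributes at least $\theta r/4$. A vertex of $V_Q$ contributes at least $\eps-\theta(r+2)$. In all these bounds, subtract $1$ if the vertex is unpaid. For $r\ge1$ this gives
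\[\Theta>\theta r(0.8q-|V_Q|)/4-\theta(r+2)|V_Q|-\theta q/50,\]
so $|V_Q|\ge q/100$.

Let $r=0$. By Lemma \ref{Kq}, if $Q$ has a low vertex that is not adjacent to the marked vertex, then it has no other low vertex. Under (S1) we get $0>\eps q-1-2\theta|V_Q|$, as required. Under (S2), a vertex with $h=1$ and $\out\ge1$ has charge at least $1$, so there are only $o(q)$ of them. There are also at most $\rho$ low vertices, so (Q1) gives $|V_Q|\ge q/2$. This proves (Q4).

Let $X_0$ consist of the chosen cliques and the vertices $z$ in (Q3). By its degree, such a $z$ belongs to no chosen clique and is associated with only one. Fold each $z$ onto a non-neighbor in its clique $Q$, and regard the folded vertex as a vertex of $Q$. It has at most $0.11q$ extra edges. In this new graph, let $\eta(v)$ be the number of extra edges of clique vertices that end at $v$. For $v\notin X_0$ this is $e(v,X_0)$. Call $v$ a \emph{hub} if $\eta(v)\ge t^{23}$.

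\smallskip\noindent\textbf{Step 2. An order on $S$.} This step takes place in $G$. Call $v\in S$ \emph{thin} if $\out(v)>q/10$. Call $v\in S-X_0$ \emph{plain} if it is neither thin nor a hub. A \emph{good pair} for $x$ is a pair of nonadjacent neighbors of $x$ in $S-X_0$, at least one of them plain. A small non-hub $x\in S-X_0$ is \emph{eligible} if it has $t^{18}$ disjoint good pairs; fix such pairs.

Start with $X=X_0$, and add vertices $v$ one at a time by these rules.
\begin{itemize}
\item[(R1)] Add $v$ if $e(v,X)\ge t^2(m(v)+1)$.
\item[(R2)] Add $v$ if it is a small non-hub with at least $q/t^{12}$ eligible neighbors.
\end{itemize}
Every small hub is added by (R1). We claim that $X$ becomes all of $S$. Suppose $Z=S-X$ is nonempty at the end. We estimate $\beta(Z)$, to which $v$ contributes at least $\beta(v)-\theta t^2(m(v)+1)$.

Let each large or thin vertex of $Z$ send $300/q$ along each of its edges in $Z$. A large vertex still contributes at least $\kappa m(v)/20$, and a thin one at least $1$. A vertex with at least $q/100$ edges to large or thin vertices of $Z$ now contributes at least $1$. Call the remaining vertices of $Z$ \emph{ordinary}.

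An ordinary vertex has at least $0.8q/t$ small neighbors in $Z$. So, by (R2), at most $2|Z|/t^{11}$ ordinary vertices are eligible. By \eqref{parallel}, at most $4t^{-19}\sum_Zh$ vertices $v$ have $e(v,Z)\ge|N(v)\cap Z|+t^{19}$. An ordinary vertex of either kind contributes at least $-2$.

Let $v$ be any other ordinary vertex. If $\out(v)\ge1.2/\theta$, it contributes at least $0.1$. Otherwise, discard a maximal family of disjoint good pairs from $N(v)\cap Z$. The remaining plain vertices form a clique, complete to the remaining non-plain vertices. At least $0.98q$ vertices of this clique are small. The non-plain vertices cannot contain more than $t$ disjoint nonadjacent pairs. If they did, we could fold $\lfloor t\rfloor+1$ such pairs, remove the small vertices of the clique, and then remove the folded vertices.

So $v$ lies in a clique in $Z$ of size at least $q-\out(v)-2t^{19}>q-\rho$. This clique avoids $X_0$, so $\out(v)>t^{20}/2$. Hence $v$ contributes at least $t^{-10}/10$, minus $1$ if it is unpaid. Each small vertex of such a clique has at most $\theta q/40$ unpaid neighbors. Double counting shows that at most $\theta|Z|$ of these vertices $v$ are unpaid.

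Altogether,
\[\beta(Z)\ge\frac{|Z|}{20t^{10}}+\frac\kappa{30}\sum_{v\in Z\text{ large}}m(v).\]
Every $v\in Z$ has at least $0.4q$ edges in $Z$, so $m(v)|Z|\ge0.4q$. It follows that $\beta(Z)>\Theta$, a contradiction. So $X=S$.

\smallskip\noindent\textbf{Step 3. Eliminating the cliques.} For each $v\in V_Q$, fix $h(v)+1$ of its extra edges in $S$, the first one leaving. For each $v\in V'_Q$ with $h(v)=1$, fix one leaving edge. Working in the graph at the end of Step 1, choose a \emph{plan} for $Q$ as follows. Each choice is uniform among the permitted vertices, and folded vertices are not permitted.
\begin{itemize}
\item Choose $x\in V_Q$.
\item Choose $y\in V'_Q$ with $\mu(x,y)=1$. If $x$ has a second fixed edge and is multiply joined to its end $z_0$, require $\mu(y,z_0)\le1$.
\item The ends outside $Q$ of the fixed edges of $x$ and $y$ are the \emph{centers}; there are at most three. For each center choose a different non-neighbor in $Q$ that has $h\le1$ and single edges to $x$ and $y$. This is its \emph{partner}.
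\end{itemize}
Call $x$, $y$ and the partners \emph{used}. By (Q2)--(Q4), each vertex is used with probability at most $3\theta$. Two plans conflict if they use adjacent vertices.

We apply Lemma \ref{sample} with two kinds of tests. First, each hub $v$ is a center of at most $\sqrt t+\eta(v)/t^{22}$ plans. Second, for each set $\Sigma$ listed below, at most $\sqrt t+|\Sigma|/t$ plans use a vertex of $\Sigma$ or a vertex joined by an extra edge to a non-hub of $\Sigma$. The sets $\Sigma$ are:
\begin{itemize}
\item the vertices with $h\le1$ in each $Q$;
\item for each $v$, its eligible neighbors, and the plain members of its fixed good pairs;
\item for each $v$ and $i\ge0$, its neighbors $u\in S$ with $2^i\le\mu(u,v)<2^{i+1}$, and those among them that were in $X$ when $v$ was added.
\end{itemize}
The expected number of conflicts at a plan is $O(t^{20}\theta)$, and the expectation in a test of the second kind is $O(t^{23}\theta|\Sigma|)$. So the lemma applies. Fix plans with no conflict that pass all tests.

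Process the cliques one at a time. For $Q$, fold each center that is still present onto its partner, keeping the name of the center. Now $x$ and $y$ have degree at most $q$. If one has smaller degree, remove both. Otherwise the two fixed edges of $x$ lowered its degree only once. Then $x$ is multiply joined to $z_0$ and $y$ is not, so Lemma \ref{twins}(b) replaces $x,y$ by a fan from $z_0$. Finally remove the rest of $Q$, other than the centers of its plan.

This is legitimate. There are no conflicts, so earlier plans have not redirected or added any edge at a used vertex. At least $q/2$ vertices of $Q$ have $h\le1$ and are not centers of any plan, and these can be removed first. A center gains at most $5t^{20}$ edges and half-edges from each plan. So its total gain is at most $\eta(v)/100$ if it is a hub, and at most $t^{44}$ otherwise. Hence the remaining vertices of $Q$ can be removed too.

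Now $X_0$ is gone. Apart from the gains of the centers, each edge to $X_0$ has either disappeared or been redirected to a center, and only edges to used vertices were redirected. Each plan has made at most three fixed good pairs of any one vertex adjacent. So every eligible vertex keeps at least $t^{18}/2$ nonadjacent fixed pairs. Also, a vertex added by (R2) has at least $q/(2t^{12})$ eligible neighbors that are not centers.

\smallskip\noindent\textbf{Step 4. Removing the rest.} Make each eligible non-center a \emph{seed}, independently with probability $t^{14}/q$. By Chernoff's bound and the symmetric Local Lemma, we can arrange that every vertex has at most $2t^{14}$ neighbors that are seeds, and every vertex added by (R2) has more than $t$.

For each seed $x$, discard its pairs that contain a seed. Divide the rest into $h(x)+1$ groups of at least $t^{17}/4$ pairs, and choose a random pair from each group. Any given vertex lies in $O(t^{-3})$ chosen pairs on average. By Lemma \ref{sample}, we can make the chosen pairs disjoint, with at most $\sqrt t+|\Sigma|/t$ of them meeting each set $\Sigma$ above.

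For each pair $u,u'$ chosen by $x$, fold $u'$ onto $u$, using the clique $\{u,x\}$. Then remove all the seeds.

Let $D$ consist of the members of chosen pairs and the non-hub centers outside $X_0$. Consider all edges from a vertex $v$ to $S$, or, if $v$ was added by (R1), the edges counted by that rule. In either case their number $E$ is at least $t^2(m(v)+1)$. Summing our tests over $i$, only $O(\sqrt t\,m(v)+E/t)=o(E)$ of these edges go to $D$ or to used vertices.

Now remove the remaining vertices outside $D$ in the order of Step 2. A vertex added by (R1) has lost $E-o(E)$ edges and gained at most $E/100$, so it is removable. A vertex added by (R2) is not a center and has lost more than $t$ edges to seeds, so it is removable too.

Each vertex that is left comes from one or two vertices of $D$, and in the second case one of them is not thin. Its degree is therefore at most $0.61q+q/20+o(q)<q$. Remove these vertices as well. Thus $G\ind S$ is AT, a contradiction.
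\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
If $Y\ne\emptyset$, it holds charge at least $\Theta$. If $Y=\emptyset$, then (S2) fails, so some nonempty set has balance at least $\Theta$; delete it. Since (S1) fails for every set, we can continue deleting nonempty sets of nonnegative balance until nothing is left. In the sum of all these balances the terms with $\theta$ cancel. So the total charge is at least $\Theta>2+2\rho$, a contradiction.
\end{proof}

Taking graphs with no half-edges and no marked vertex gives the main theorem.

\begin{thm}\label{main}
Let $k$ be sufficiently large. If a multigraph $G$ is $(k-1)$-colorable and $2\size{G[S]}<C|S|+2$ for every nonempty $S\subseteq V(G)$, then $\AT(G)\le k-1$.
\end{thm}

\section{Corollaries: the sparsest critical graphs}
\begin{cor}\label{edges}
Let $k$ be sufficiently large, and let $G$ be $k$-AT-critical, online $k$-list-critical or $k$-list-critical. Then $G$ satisfies \eqref{KYbound}, with equality if and only if $G$ is $k$-Ore. If $\chi(G)<k$, then $2\size G\ge C|G|+2$.
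\end{cor}
\begin{proof}
By Lemma \ref{irr}, $G$ is irreducible. If it is $(k-1)$-colorable, then \eqref{whole} gives $2\size G\ge C|G|+2$. Otherwise $G$ has a $k$-critical subgraph. This subgraph is spanning, because $G-v$ is $(k-1)$-colorable for every $v$. So the bound and the case of equality follow from \cite{KY,KYB}.
\end{proof}

The bound is attained for all three notions. In a $k$-Ore graph, every nonempty set $S$ satisfies $2\size S\le C|S|-(C-2)$ \cite[Section 2]{KYB}. So by Theorem \ref{main}, all its proper subgraphs have Alon--Tarsi number at most $k-1$. Thus every $k$-Ore graph is critical in all three senses, and the minimum number of edges is known exactly for every $n\ge k$ with $n\equiv1\pmod{k-1}$.

\begin{cor}\label{mad}
Let $k$ be sufficiently large. For graphs of maximum average degree at most $k-\frac2{k-1}$, being $(k-1)$-colorable, being $(k-1)$-choosable, being online $(k-1)$-choosable and having $\AT\le k-1$ are equivalent.
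\end{cor}
\begin{proof}
Each property implies the one before it, and Theorem \ref{main} shows that the first implies the last.
\end{proof}

\end{document}
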